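\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,a4wide,hyperref}

\def\Z{\mathbb Z}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\HH{\mathcal H}
\def\M{\mathcal M}
\def\CC{\mathcal C}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\tpi{\tilde\pi}
\newcommand{\tp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{\bf Long time behavior of the planar stochastic Ising model: the spectral gap and the Fisher--Huse law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We study the Glauber dynamics of the planar Ising model at any temperature below the critical one. We prove that its spectral gap in a square of side $L$ with plus boundary condition is $L^{-1+o(1)}$, and that the spin autocorrelation in the plus phase is $\exp(-t^{1/2+o(1)})$. These are the exponents predicted by the droplet theory of Fisher and Huse. The main tool is a trace inequality for an interface, obtained by thickening the seam between a translated and an untranslated copy of it. This inequality is then used simultaneously on many caps of the convex hull of the droplets.
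\end{abstract}

\section{Introduction}

A cold ferromagnet relaxes slowly even when one of its two phases has been selected. Thermal fluctuations occasionally create a large droplet of the other phase, which can only disappear through the motion of its boundary. According to Lifshitz \cite{Li}, this motion is driven by curvature, so a droplet of radius $L$ lives for a time of order $L^2$. In the plane, such a droplet has probability $e^{-cL}$. Huse and Fisher \cite{HF} predicted on this basis that time correlations in a pure phase decay like $e^{-c\sqrt t}$. In finite volume, the corresponding conjecture is that the spectral gap in a square of side $L$ with plus boundary condition has order $1/L$, see \cite{BM,LMST}. In this paper we establish both exponents.

\subsection{The stochastic Ising model}

Fix $\beta>\beta_c=\frac12\ln(1+\sqrt2)$. Constants $c,C>0$ depend only on $\beta$. For a finite set $V\subset\Z^2$ and a configuration $\xi$ outside $V$, the Ising measure on $\{-1,1\}^V$ is
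$$
\pi_V^\xi(\sigma)\propto\exp\Big(\beta\sum\sigma_z\sigma_{z'}\Big).
$$
The sum runs over the edges meeting $V$, and $\sigma$ is extended by $\xi$. We write $\pi_V^\pm$ when $\xi\equiv\pm1$. Let $E_B$ be the conditional expectation given the spins outside $B$. The Glauber dynamics has generator $\sum_{z\in V}(E_z-I)$, semigroup $P_t$ and dissipation
$$
\D(f):=\sum_{z\in V}\|f-E_zf\|^2,
$$
where $\|\cdot\|$ is the $L^2$ norm for the measure at hand. The spectral gap is the best constant in the Poincar\'e inequality $\gap\cdot\Var(f)\le\D(f)$.

The dynamics is also defined on $\Z^2$, where it is reversible for the plus phase $\pi^+=\lim_{V\uparrow\Z^2}\pi_V^+$. The spin autocorrelation is
$$
\CC(t):=\pi^+(\sigma_0P_t\sigma_0)-\pi^+(\sigma_0)^2=\Var_{\pi^+}(P_{t/2}\sigma_0).
$$

For the square with plus boundary condition and large $\beta$, Martinelli \cite{Ma} bounded the inverse gap by $\exp(L^{1/2+o(1)})$, and Martinelli and Toninelli \cite{MT} by $\exp(L^{o(1)})$. Lubetzky, Martinelli, Sly and Toninelli \cite{LMST} reached $L^{C\ln L}$ for all $\beta>\beta_c$, and deduced that $\CC(t)\le\exp(-e^{c\sqrt{\ln t}})$. Gheissari and Sly \cite{GS} gave a quasi-polynomial bound that is uniform in large $\beta$. Very recently, Ganguly and Gheissari \cite{GG} proved a polynomial bound on the mixing time, hence on the inverse gap. In the other direction, Bodineau and Martinelli \cite{BM} showed that, for all $\beta>\beta_c$,
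\begin{equation}\label{BM}
\gap\le C(\ln L)^C/L .
\end{equation}
They also bounded from below, by $\exp(-t^{1/2+o(1)})$, a coupling probability related to $\CC(t)$.

\subsection{Notations and classical tools}

Paths and clusters use nearest neighbors, and $\partial V$ is the outer boundary of $V$. Diameters and distances between sites are measured in the maximum norm. Distances to lines and segments, and the norm $|\cdot|$, are Euclidean.

\medskip
\noindent{\bf Monotonicity and screening.} We use freely the FKG inequality, the monotonicity of $\pi_V^\xi$ in $\xi$, and the order preserving coupling of the dynamics. If spins are revealed one at a time, by a rule depending only on those already seen, the unrevealed spins follow an Ising measure. To \emph{explore} from a set means to reveal the minus clusters meeting it, together with their neighbors.

Exploring under a monotone coupling gives the \emph{screening property}, a standard form of disagreement percolation \cite{vdBM}. If $\xi=+1$ on $\partial V\setminus B$, then $\pi_V^\xi$ and $\pi_V^+$ can be coupled so that the samples differ only within distance $1$ of $B$ or of a minus cluster of the first sample adjacent to $B$.

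By \cite{CCS} and monotonicity, for all $V$ and $z$,
\begin{equation}\label{tail}
\pi_V^+(\text{the minus cluster of $z$ has diameter}\ge k)\le Ce^{-ck},
\end{equation}
even if diagonal steps are allowed in clusters. Comparing $\pi_V^+$ and $\pi_{V'}^+$ with $\pi^+_{V\cup V'}$ by screening, we get for their marginals on any set $A$
\begin{equation}\label{mix}
\big\|\pi_V^+|_A-\pi_{V'}^+|_A\big\|_{\rm TV}\le C|A|\,e^{-c\,{\rm dist}(A,\,V\triangle V')}.
\end{equation}
All of this holds with the signs reversed.

\medskip
\noindent{\bf Duality.} Let $w=e^{-2\beta}$. For a finite subgraph $G$ of the dual lattice, set
$$
Z_G(A):=\sum_{\omega\subset G,\ \partial\omega=A}w^{|\omega|},\qquad \tp{uv}_G:=\frac{Z_G(\{u\}\triangle\{v\})}{Z_G(\emptyset)},
$$
where $\omega$ is a set of edges and $\partial\omega$ is its set of odd vertices. Then $\tp{uv}_G$ is the two-point function of the dual, high temperature, Ising model. By the Griffiths inequalities, it increases with $G$ to a limit $\tp{uv}$, it is at least $\tp{uz}_G\tp{zv}_G$, and it is at least $w$ if $uv$ is an edge of $G$.

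We quote three facts, see \cite{PV}, and \cite{CIV} for the first one. The surface tension $\tau$ is a norm on $\mathbb R^2$, and
\begin{gather}
c(1+|v-u|)^{-1/2}e^{-\tau(v-u)}\le\tp{uv}\le e^{-\tau(v-u)},\label{OZ}\\
\tau(p)+\tau(p')-\tau(p+p')\ge c\,(|p|+|p'|-|p+p'|),\label{STI}\\
\tp{uv}\le\tp{uv}_{G}+\sum_z\tp{uz}\tp{zv}.\label{Simon}
\end{gather}
In \eqref{Simon}, $G$ is an induced subgraph containing $u,v$, and $z$ runs over its vertices having a neighbor outside $G$. Iterating \eqref{STI}, if $\theta$ is the unit vector along $p_1+\dots+p_k$, we have
\begin{equation}\label{excess}
\sum_i\tau(p_i)-\tau\Big(\sum_ip_i\Big)\ge c\max_i\,(|p_i|-p_i\cdot\theta).
\end{equation}

\subsection{Main results and organization of the paper}

\begin{theorem}[Spectral gap]\label{th:gap}
Let $\beta>\beta_c$. For all $L\ge2$, all $\Lambda\subset\{1,\dots,L\}^2$ and all $f$,
$$
\Var_{\pi_\Lambda^+}(f)\le L\,e^{C(\ln L)^{2/3}}\,\D(f).
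$$
In view of \eqref{BM}, the spectral gap of the square with plus boundary condition is $L^{-1+o(1)}$.
\end{theorem}

\begin{theorem}[Fisher--Huse law]\label{th:FH}
Let $\beta>\beta_c$. For all large $t$,
$$
\exp\big(-\sqrt t\,(\ln t)^4\big)\le\CC(t)\le\exp\big(-\sqrt t\,e^{-C(\ln t)^{2/3}}\big).
$$
\end{theorem}

We do not remove the subpolynomial factors, which the conjectures in their strongest form do not contain.

The strategy has a parallel in the work of Alfaro and Chainais-Hillairet \cite{AC} on the field-road diffusion model. They thicken the lower dimensional part of the system so as to work with a single measure. They then double the variables and join two states by a path whose legs are charged to different terms of the dissipation. One leg is an exchange term and another is a trace inequality.

Here the lower dimensional object is the seam along which a translated half of an interface meets the other half. Once the seam is thickened, the glued configuration has a small density with respect to equilibrium. Moving the seam along the interface gives a trace inequality whose constant is essentially the length. We then let the boundary condition evolve, coupled to the bulk by an exchange term. No statement of \cite{AC} is used, nor any of the bounds of \cite{LMST,GG}.

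The trace inequality is a relative of the moving particle estimate for exclusion processes \cite{KOV}. Caps of size $L^{2/3}\times L^{1/3}$ are familiar from the mean curvature approach to mixing times of Caputo, Martinelli and Toninelli \cite{CMT}. A single cap would only give an inverse gap $L^{4/3+o(1)}$. We reach the exponent $1$ by adding up the dissipation of many caps, on scales adapted to the configuration.

\medskip
Section \ref{s:prelim} collects equilibrium estimates and Poincar\'e inequalities at logarithmic scales. Section \ref{s:interface} treats one interface and one cap. Theorem \ref{th:gap} is proved in Section \ref{s:box}, and Theorem \ref{th:FH} in Section \ref{s:plus}.

\section{Preliminary results}\label{s:prelim}

Up to the end of Section \ref{s:box}, $L$ is large and
$$
r:=\lceil(\ln L)^{10/9}\rceil .
$$
A path or a cluster is \emph{long} if its diameter is at least $r$. The letter $\Theta$ stands for a quantity bounded by $e^{C(\ln L)^{2/3}}$, and $\eps$ for a quantity bounded by $Ce^{-cr}$. Both may change from line to line. Thus $\Theta$ absorbs $e^{Cr^{3/5}}$, and $\eps$ absorbs any fixed power of $L$.

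\subsection{The interface at equilibrium}\label{ss:eq}

The estimates of this subsection follow the random line method of \cite{PV}.

\begin{lemma}[Two-point function in a strip]\label{lem:2pt}
Let $u,v$ be dual sites with $D=v_1-u_1$ large and $|v_2-u_2|\le2D$. Let $G_0$ be induced by the dual sites with abscissa in $[u_1,v_1]$ at vertical distance at most $\sqrt D\ln D$ from $[u,v]$. Then $\tp{uv}_{G_0}\ge D^{-C}e^{-\tau(v-u)}$.
\end{lemma}

\begin{proof}
Let $k=\lceil A\ln D\rceil$. Pick dual sites $u',v'$ within distance $1$ of $[u,v]$, with abscissas $u_1+k$ and $v_1-k$. Let $z$ be a boundary vertex of $G_0$. By \eqref{excess}, $\tau(z-u')+\tau(v'-z)-\tau(v'-u')$ is at least $ck$ if $z$ is on a vertical side, and at least $c(\ln D)^2$ otherwise. For a large constant $A$, \eqref{OZ} and \eqref{Simon} therefore give $\tp{u'v'}_{G_0}\ge\frac12\tp{u'v'}$. We conclude with $\tp{uv}_{G_0}\ge w^{Ck}\tp{u'v'}_{G_0}$ and \eqref{OZ}.
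\end{proof}

Fix a slope $|s|\le1$ and a real $q$. We call $y(z):=z_2-sz_1-q$ the \emph{height} of $z$. For $n$ large and $M\le10n$, let
\begin{equation}\label{R}
R:=\{z\in\Z^2:\ 1\le z_1\le n,\ 0\le y(z)\le M\}.
\end{equation}
Let $x,x'$ be dual sites with abscissas $\frac12$ and $n+\frac12$. Assume that their heights differ by at most $3$ and lie in $[2\sqrt n\ln n,\,M-2\sqrt n\ln n]$. The Dobrushin measure $\pi^{x,x'}$ is the Ising measure on $R$ with $-1$ on the arc of $\partial R$ below $x,x'$ and $+1$ on the other arc.

Let $G$ consist of the dual edges crossing an edge that meets $R$. Let $\omega\subset G$ be the set of those separating opposite spins. The map $\sigma\mapsto\omega$ is a bijection onto $\{\partial\omega=\{x,x'\}\}$, and $\omega$ has probability proportional to $w^{|\omega|}$.

Add to $\omega$ the horizontal half-lines to the left of $x$ and to the right of $x'$. Follow the edges from the left half-line. At a vertex of degree four, pair north with east and south with west. The resulting path is the \emph{interface} $\lambda$. With its corners rounded, it is a simple curve. Given $\lambda$, the free spins above it have a plus boundary condition, and those below it have a minus one.

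Let $\alpha$ be a possible initial piece of $\lambda$. Let $\Delta(\alpha)$ consist of its edges, together with all edges at the interior vertices where $\alpha$ does not use one of the two pairings. Then $\lambda$ begins with $\alpha$ if and only if $\omega$ and $\alpha$ coincide on $\Delta(\alpha)\cap G$. Equivalently, the spins on the set $S(\alpha)$ of sites bordering an edge of $\Delta(\alpha)$ are $+1$ to the left of $\alpha$ and $-1$ to its right. The same notation applies to final pieces and to $\lambda$ itself. The primal edges crossing $\Delta(\alpha)$ connect $S(\alpha)$ to the complement of $R$. Hence
\begin{equation}\label{weight}
Z_{G\setminus\Delta(\alpha)}(\emptyset)/Z_G(\emptyset)=\pi_R^+\big(\sigma=+1\text{ on }S(\alpha)\big),
\end{equation}
and likewise for the union of an initial and a final piece.

Let $I=[a,a']$, where $\frac12\le a<a'\le n+\frac12$ are half-integers. The \emph{pair of $I$} is $(\alpha,\alpha')$, where $\alpha$ is $\lambda$ up to its first vertex $u$ of abscissa $a$, and $\alpha'$ is $\lambda$ from its last vertex $v$ of abscissa $a'$. Write $G'=G\setminus(\Delta(\alpha)\cup\Delta(\alpha'))$, and let $|\alpha|$ count the edges of $\alpha$ in $G$. Summing over the rest of $\omega$ gives
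\begin{equation}\label{pair}
\pi^{x,x'}(\alpha,\alpha')=w^{|\alpha|+|\alpha'|}\;\pi_R^+\big(\sigma=+1\text{ on }S(\alpha)\cup S(\alpha')\big)\,\frac{\tp{uv}_{G'}}{\tp{xx'}_G}.
\end{equation}

Distinct initial pieces $\gamma$, stopped at their first visit to a vertex $z$, impose incompatible conditions on $\omega$. Therefore $\sum_\gamma w^{|\gamma|}Z_{G\setminus\Delta(\gamma)}(\emptyset)\le Z_G(\emptyset)\tp{xz}_G$, and the same argument works in subgraphs and for final pieces. With the Griffiths inequalities, this yields
\begin{equation}\label{BK}
\pi^{x,x'}(z\in\lambda)\le\frac{\tp{xz}\tp{zx'}}{\tp{xx'}_G},\qquad
\pi^{x,x'}(\text{the pair of $I$ has tips }u,v)\le\frac{\tp{xu}\tp{uv}\tp{vx'}}{\tp{xx'}_G}.
\end{equation}
The first bound, \eqref{OZ}, \eqref{excess} and Lemma \ref{lem:2pt} give, for all $d>0$,
\begin{equation}\label{fluct}
\pi^{x,x'}\big(|y(z)-y(x)|\ge d\text{ for some vertex $z$ of $\lambda$ in $G$}\big)\le n^Ce^{-cd^2/n}.
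\end{equation}

\begin{lemma}[Confinement by a half-plane]\label{lem:conf}
Let $V$ have diameter at most $D$, with $D$ large. Let $\Pi$ be a half-plane with $\xi=+1$ on $\partial V\cap\Pi$, and let $10\sqrt D\ln D\le h\le D$. Under $\pi_V^\xi$, the probability that $V$ contains a minus path of diameter at least $\rho$, all of whose sites are at distance at least $h$ from $\Pi^c$, is at most $D^C(e^{-ch^2/D}+e^{-c\rho})$.
\end{lemma}

\begin{proof}
By a lattice symmetry we may take $\Pi=\{y\ge0\}$ with $|s|\le1$. If $\partial V\subset\Pi$, we use \eqref{tail}. Otherwise $V\cap\Pi$ lies in a translate of \eqref{R} with $n=\lceil D\rceil+1$ and $M=3D$. Put $x,x'$ at height $h/2$, up to rounding. The event is decreasing, and on $V\cap\Pi$ the measure $\pi_V^\xi$ dominates $\pi^{x,x'}$. We apply \eqref{fluct} with $d=h/4$, and then \eqref{tail} above $\lambda$.
\end{proof}

\subsection{Poincar\'e inequalities at small scales}

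We first recall the classical bound by canonical paths \cite{JS,Ma}, with its proof by doubling of variables.

\begin{lemma}[Thin sets]\label{lem:thin}
Assume that the sites of $B$ can be ordered so that at most $m$ edges join any initial segment to the rest of $B$. Then $\Var(f)\le C|B|e^{4\beta m}\D(f)$ under every measure $\pi=\pi_B^\xi$.
\end{lemma}

\begin{proof}
Given $\sigma,\sigma'$, exchange their first $i$ spins to obtain $\zeta_i,\zeta_i'$. This map is a bijection, and $\pi(\sigma)\pi(\sigma')\le e^{4\beta m}\pi(\zeta_i)\pi(\zeta_i')$. We insert this in
$$
2\Var(f)=\sum_{\sigma,\sigma'}\pi(\sigma)\pi(\sigma')(f(\sigma)-f(\sigma'))^2\le|B|\sum_i\sum_{\sigma,\sigma'}\pi(\sigma)\pi(\sigma')(f(\zeta_i)-f(\zeta_{i-1}))^2 .
$$
The claim follows since the flip rates are bounded below.
\end{proof}

We say that $(V,\xi)$ is a \emph{two-phase domain} of size $D$ if $V$ has diameter at most $D$ and splits into sets $U_+$, $K$, $U_-$, possibly empty, such that:
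\begin{itemize}
\item $K$ lies within distance $3$ of a segment of length at most $D$;
\item no edge joins $U_+$ to $U_-$;
\item $\xi=\pm1$ at the sites of $\partial V$ adjacent to $U_\pm$.
\end{itemize}
The next bound adapts the block argument of \cite{Ma}. We shall use twice that, for contractions $A_i$,
\begin{equation}\label{tele}
\|f-A_1\cdots A_kf\|\le\sum_i\|f-A_if\|.
\end{equation}

\begin{lemma}[Two-phase domains]\label{lem:two}
In a two-phase domain of size $D\ge1$, we have $\Var(f)\le e^{CD^{3/5}}\D(f)$.
\end{lemma}

\begin{proof}
We may take $D$ large. Let $\pi=\pi_V^\xi$ and $h=\lceil D^{3/5}\rceil$. If $K=\emptyset$, take a point of $V$ as the segment. For $j\ge0$, let $Q_j$ be the rectangle obtained by fattening the segment by $j+3$ in its own direction and in the orthogonal one. Let $Q_{-1}=\emptyset$. Then $K\subset Q_0$, and $V\subset Q_N$ for some $N\le CD$.

Condition on arbitrary spins in $V\cap Q_j$, with $j\ge0$. The spins in the two sets $U_\pm\setminus Q_j$ become independent, and their boundary conditions are $\pm1$ outside $Q_j$. Apply Lemma \ref{lem:conf}, with $\rho=h/2$ and with both signs, to the four half-planes exterior to $Q_j$. By screening, the conditional law outside $Q_{j+3h}$ is within $\eta:=D^Ce^{-cD^{1/5}}$, in total variation, of a law which does not depend on the conditioning.

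Let $\pi_j=\pi(\,\cdot\mid\sigma=-1\text{ on }V\cap Q_j)$ and $B_j=V\cap Q_{j+3h}\setminus Q_{j-1}$. The marginals of $\pi_j$ and $\pi_{j-1}$ outside $B_j$ are within $2\eta$ of each other. Hence so are $\pi_jE_{B_j}$ and $\pi_{j-1}$. It follows that the kernel $T=E_{B_N}\cdots E_{B_0}$, started from the all minus state, is within $1/8$ of $\pi$. The same holds from the all plus state.

Since $T$ is monotone, $\osc Tg\le\frac14\osc g$ for increasing $g$. Any $f$ is a difference of two increasing functions of oscillation at most $(|V|+1)\osc f$, and $\osc f\le e^{CD^2}\|f\|$. So there is $k\le CD^2$ such that $\|T^kf\|\le\frac12\|f\|$ whenever $\pi(f)=0$. By \eqref{tele},
$$
\tfrac12\|f\|\le k\sum_j\|f-E_{B_j}f\|.
$$
Each $B_j$ splits into at most four parts, lying in rectangles of width $Ch$ and joined by at most $Ch$ edges. We order each part along its length, and apply Lemma \ref{lem:thin} with $m=Ch$.
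\end{proof}

This is enough to control the configurations without droplets. Below we use the interpolation inequality $\|A\|_{2\to2}^2\le\|A\|_{1\to1}\|A\|_{\infty\to\infty}$.

\begin{proposition}[No long cluster]\label{prop:small}
Let $V$ have diameter at most $3L$, let $\pi=\pi_V^+$, and let $\mathcal N$ be the event that there is no long minus cluster. Then
$$
\|(f-\pi(f))\one_{\mathcal N}\|\le(\Theta\,\D(f))^{1/2}+\eps\|f\|.
$$
\end{proposition}

\begin{proof}
For $i=1,2,3$, let $\Gamma_i$ be the set of sites having a coordinate equal to $100ir$ modulo $300r$. Reveal $\Gamma_i$ and explore from it. Let $U_i(\sigma)$ be the unrevealed set, and $T_i$ the conditional expectation given the exploration. Thus $T_i$ resamples $U_i(\sigma)$ with a plus boundary condition. The components of $U_i(\sigma)$ have diameter at most $300r$. Lemma \ref{lem:two} and tensorization give $\|f-T_if\|^2\le\Theta\,\D(f)$.

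Let $\sigma,\sigma'\in\mathcal N$ differ on a set $W$. Then $U_i(\sigma)\triangle U_i(\sigma')$ lies within distance $r$ of $\Gamma_i$ and within distance $r+1$ of $W$. By \eqref{mix} and \eqref{tail}, we can couple the two updates so that, except with probability $\eps$, the new configurations are in $\mathcal N$ and differ only at sites within distance $3r$ of both $\Gamma_i$ and $W$.

No site is within distance $9r$ of all three grids. Hence, for $T=T_1T_2T_3$, the laws $T(\sigma,\cdot)$ and $T(\sigma',\cdot)$ are within $\eps$. Since $\pi T=\pi$ and $\pi(\mathcal N^c)\le\eps$, the operator $f\mapsto\one_{\mathcal N}(Tf-\pi(f))$ has norm at most $\eps$ on $L^\infty$. Its norm is at most $2$ on $L^1$, hence at most $\eps$ on $L^2$. We conclude with \eqref{tele}.
\end{proof}

\section{Long time behavior of a single interface}\label{s:interface}

Throughout this section we assume that
\begin{equation}\label{scales}
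|s|\le\tfrac14,\qquad r\sqrt n\le H\le n\le L,
\end{equation}
so that $n,H\ge r^2$. The set $R$ is given by \eqref{R} with $M=4H$. Let $J=\Z\cap[H/10,\,7H/2]$. For $j\in J$, let $\pi^j$ be the Dobrushin measure whose endpoints have heights in $[j,j+1)$, and let $\D^j$ be its dissipation.

\subsection{A trace inequality and the removal of a cap}

The first result bounds the effect of raising the boundary condition by one unit.

\begin{theorem}[Trace inequality]\label{th:trace}
If $j,j+1\in J$, then for every function $g$ of the spins in $R$,
$$
|\pi^{j+1}(g)-\pi^j(g)|\le\big(\Theta\,n\,\D^j(g)\big)^{1/2}+\eps\|g\|_\infty .
$$
\end{theorem}

The second one is the estimate we need later. It allows any boundary condition below the base line. Its error term is in $L^2$, which matters because the slowest functions are carried by exponentially rare configurations.

\begin{theorem}[Removal of a cap]\label{th:cap}
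Let $V\subset R\cap\{y\le2H\}$, and let $\xi=+1$ on $\partial V\cap\{y\ge0\}$. Denote by $S_b$ the event that $V\cap\{y\ge bH\}$ contains a long minus path. Then, under $\pi_V^\xi$,
$$
\|f\one_{S_{0.8}}\|^2\le\Theta\,nH^2\,\D(f)+\eps\|f\|^2 .
$$
\end{theorem}

\subsection{Thickening the seam, proof of Theorem \ref{th:trace}}

Let $\mathbf e=(0,1)$, and write
$$
\pi=\pi^j=\pi^{x,x'},\qquad\tpi=\pi^{x+\mathbf e,x'},\qquad\pi'=\pi^{j+1}=\pi^{x+\mathbf e,x'+\mathbf e}.
$$
These measures, and their dissipations, agree up to bounded factors.

A \emph{seam} is an interval $I=[a,a']$ as in subsection \ref{ss:eq}, with $r\le a'-a\le4r$. Its pair is \emph{regular} if $|v_2-u_2|\le a'-a$ and if the vertices of $\alpha,\alpha'$ in $G$ have heights in $[H/20,\,3.6H]$. Under each of the three measures, the pair is regular except with probability $\eps$. For the heights this is \eqref{fluct}. For the slope, note that if $|v_2-u_2|>a'-a$, then the angle between $v-u$ and $x'-x$ is bounded below. We then use the second bound in \eqref{BK}, together with \eqref{excess} and Lemma \ref{lem:2pt}.

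\begin{lemma}[Gluing across a seam]\label{lem:glue}
For a regular pair, $\pi(\alpha,\alpha')\le r^C\,\tpi(\alpha+\mathbf e,\alpha')$. Moreover, the law of $\lambda+\mathbf e$ under $\pi$ is within $\eps$, in total variation, of the law of $\lambda$ under $\pi'$.
\end{lemma}

\begin{proof}
We compare the factors in \eqref{pair}. The Griffiths inequalities give $\tp{x+\mathbf e,x'}_G\le w^{-1}\tp{xx'}_G$. For the original pair, $\tp{uv}_{G'}\le e^{-\tau(v-u)}$. For the new pair, no edge with both abscissas in $I$ is removed from $G$. By Lemma \ref{lem:2pt}, the corresponding factor is thus at least $r^{-C}e^{-\tau(v-u)}$.

For the remaining factor, enumerate $S(\alpha)\cap R$ as $z^1,z^2,\dots$ and write
$$
\pi_R^+\big(\sigma=+1\text{ on }S(\alpha)\cup S(\alpha')\big)=\pi_R^+\big(\sigma=+1\text{ on }S(\alpha')\big)\prod_i\pi^+_{R_i}(\sigma_{z^i}=+1),
$$
with $R_i=R\setminus(S(\alpha')\cup\{z^1,\dots,z^{i-1}\})$. Do the same for $\alpha+\mathbf e$. Each term of the product is at least $\frac12$. Up to translation, the two $i$-th domains agree within distance $r-2$ of $z^i$. By \eqref{mix}, the ratio of the two products is $1+O(\eps)$. This proves the first claim.

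By \eqref{weight}, the probability of $\lambda$ is proportional to $w^{|\lambda|}\pi_R^+(\sigma=+1\text{ on }S(\lambda))$. The same product formula shows that translation changes this weight by a factor $1+O(\eps)$, as long as the heights of $\lambda$ lie in $[H/20,\,3.6H]$. With \eqref{fluct}, this proves the second claim.
\end{proof}

Let $\F_I$ be the $\sigma$-algebra generated by the pair of $I$. Let $\HH_I$ be generated by $\lambda$ and the spins within distance $2$ of $u$ or $v$.

\begin{lemma}[Relaxing a seam]\label{lem:local}
In $L^2(\tpi)$,
$$
\|\tpi(g\mid\HH_I)-\tpi(g\mid\F_I)\|\le\big(\Theta\,\D_I(g)\big)^{1/2}+\eps\|g\|_\infty,
$$
where $\D_I$ is the part of the dissipation of $\tpi$ due to sites with abscissa within $Cr$ of $I$.
\end{lemma}

\begin{proof}
Condition on a regular pair. We obtain an Ising measure $\nu$ on $V=R\setminus(S(\alpha)\cup S(\alpha'))$. The curve formed by $\alpha$, $[u,v]$ and $\alpha'$ is simple once rounded, so it divides the plane into an upper and a lower part. Let $K$ be the set of sites of $V$ within distance $3$ of $[u,v]$. Let $U_+$ and $U_-$ be the upper and lower parts of $V\setminus K$. No edge leaving $U_\pm$ crosses the curve. The fixed spins are $+1$ in the upper part and $-1$ in the lower part. So $V$ is a two-phase domain. We call a site \emph{wrong} if it is a minus of $U_+$ or a plus of $U_-$.

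We use three squares $Q_1\subset Q_2\subset Q_3$ centered at $u$. The first one has radius $Ar$. As in \eqref{BK}, the part of $\lambda$ between $u$ and $v$ visits $z$ with probability at most
$$
\tp{uz}\tp{zv}/\tp{uv}_{G'}\le w^{-8r}e^{-c|z-u|}.
$$
We fix the constant $A$ so large that $K\subset Q_1$ and that, except with probability $\eps$, this part of $\lambda$ stays within distance $Ar-2$ of $u$. Let $\G$ be generated by the spins in $Q_1$. The event just described belongs to $\G$, and on it $\G$ determines $\HH_I$. It is therefore enough to bound $\nu(g\mid\G)-\nu(g)$.

Given $\G$, the spins in the two sets $U_\pm\setminus Q_1$ are independent. Their boundary conditions are $\pm1$ except at $CAr$ sites, so their density with respect to the pure measures is at most $e^{CAr}$. By \eqref{tail}, there is a constant $A'$ such that all wrong clusters of $V\setminus Q_1$ have diameter at most $A'r$, except with conditional probability $\eps$. Give $Q_2$ and $Q_3$ the radii $(A+2A')r$ and $(A+4A')r$. By screening,
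\begin{equation}\label{far}
|\nu(\varphi\mid\G)-\nu(\varphi)|\le\eps\|\varphi\|_\infty\quad\text{if $\varphi$ depends only on the spins outside $Q_2$.}
\end{equation}

Now reveal $V\setminus Q_3$, and then repeatedly the neighbors of revealed wrong sites. Stop and declare failure if this would reveal a site of $Q_2$. Failure has probability at most $\eps$. Otherwise, the unrevealed set is a two-phase domain of size $Cr$. Let $\bar g$ be the conditional expectation of $g$ given this exploration. Lemma \ref{lem:two} gives
$$
\nu\big((g-\bar g)^2\big)\le\Theta\sum_{z\in V\cap Q_3}\nu\big((g-E_zg)^2\big)+\eps\|g\|_\infty^2 .
$$
By \eqref{far} applied to $\bar g$, we have $\|\nu(g\mid\G)-\nu(g)\|\le\|g-\bar g\|+\eps\|g\|_\infty$ in $L^2(\nu)$. Averaging over the pair ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:trace}]
Cut $[\frac12,n+\frac12]$ into consecutive seams $I_1,\dots,I_m$ of lengths between $r$ and $2r$. Sample $\lambda$ from $\pi$, and let $(\alpha_k,\alpha_k')$ be the pair of $I_k$. At the price of an error $\eps\|g\|_\infty$, we work on the event that all these pairs are regular. Set
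$$
g_k:=\tpi(g\mid\alpha_k+\mathbf e,\ \alpha_k'),\qquad g_k^*:=\tpi(g\mid\alpha_k+\mathbf e,\ \alpha_{k+1}').
$$
We go from $\pi(g)$ to $\pi'(g)$ in three legs.

$(i)$ \emph{The left end.} The piece $\alpha_1$ is the half-line, so $\pi(g)$ is the mean of $\pi(g\mid\alpha_1')$. The density $d\pi/d\tpi$ is bounded above and below. It depends on a single spin next to $x+\mathbf e$, so it is $\HH_{I_1}$-measurable. Hence the mean of $|\pi(g\mid\alpha'_1)-g_1|$ is at most $C\|\tpi(g\mid\HH_{I_1})-\tpi(g\mid\F_{I_1})\|$.

$(ii)$ \emph{Moving the seam.} Let $I=I_k\cup I_{k+1}$, which is a seam. The pair $(\alpha_k+\mathbf e,\alpha'_{k+1})$ is a truncation of both $(\alpha_k+\mathbf e,\alpha'_k)$ and $(\alpha_{k+1}+\mathbf e,\alpha'_{k+1})$. By Lemma \ref{lem:glue} and Jensen's inequality, for $i=k,k+1$ the mean of $(g_i-g_k^*)^2$ is at most
$$
r^C\|\tpi(g\mid\F_{I_i})-\tpi(g\mid\F_I)\|^2\le r^C\|\tpi(g\mid\HH_I)-\tpi(g\mid\F_I)\|^2 .
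$$

$(iii)$ \emph{The right end.} The piece $\alpha_m'$ is the half-line, so $g_m$ depends only on $\alpha_m+\mathbf e$. By the second claim of Lemma \ref{lem:glue}, we may sample this piece from $\pi'$, at the price of $\eps\|g\|_\infty$. As in $(i)$, the mean of $g_m$ is then within $C\|\tpi(g\mid\HH_{I_m})-\tpi(g\mid\F_{I_m})\|$ of $\pi'(g)$.

We bound each of these terms by Lemma \ref{lem:local}. There are at most $Cn$ of them, and each site contributes to at most $C$ of the forms $\D_I$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Moving the boundary, proof of Theorem \ref{th:cap}}

We first show that the cap is cleared with positive probability, whatever the initial state.

\begin{lemma}[Clearing time]\label{lem:clear}
In the setting of Theorem \ref{th:cap}, there is $T\le\Theta nH^2$ such that $P_T(\sigma,S_{0.4})\le\frac{49}{50}$ for all $\sigma$.
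\end{lemma}

\begin{proof}
$(i)$ \emph{A bulk-boundary system.} On $J\times\{-1,1\}^R$, consider the measure $\mu(j,\sigma)=\pi^j(\sigma)/|J|$ and the following reversible process $(j_t,Y_t)$. The spins follow the Glauber dynamics of $\pi^{j}$. The index jumps to $j\pm1\in J$ at rate $\min(1,\pi^{j\pm1}(\sigma)/\pi^j(\sigma))$, which is bounded below. Writing $f_j=f(j,\cdot)$, the dissipation thus controls a bulk term and an exchange term:
$$
\D_\mu(f)\ge\frac c{|J|}\Big(\sum_j\D^j(f_j)+\sum_j\pi^{j+1}\big((f_{j+1}-f_j)^2\big)\Big).
$$
Start from $\mu(\,\cdot\mid j\ge3H)$, and let $f$ be the density at time $t$ with respect to $\mu$. Then $f\le C$, and $\D_\mu(f)\le C/t$ by the spectral theorem. Let $p(j)=\pi^j(f_j)=|J|\,\mathbb P(j_t=j)$. We split
$$
p(j+1)-p(j)=\pi^{j+1}(f_{j+1}-f_j)+\big(\pi^{j+1}(f_j)-\pi^j(f_j)\big).
$$
The first term is charged to the exchange term, and the second one to Theorem \ref{th:trace}. This gives
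$$
\sum_j|p(j+1)-p(j)|\le|J|\,(\Theta n/t)^{1/2}+\eps .
$$
For some $t=t_1\le\Theta nH^2$, the right-hand side is at most $\frac12$. Since $p$ has average $1$, we get $p\ge\frac12$, and so $\mathbb P(j_{t_1}\le0.3H)\ge\frac1{40}$. By \eqref{fluct}, \eqref{tail} and $f\le C$, the configuration $Y_{t_1}$ has no long minus path in $R\cap\{y\ge0.4H\}$ with probability at least $\frac1{40}-\eps$.

$(ii)$ \emph{Comparison.} Let $X$ be the dynamics of $\pi_V^\xi$, from any initial state. On $\partial V\cap\{y\ge0\}$ we have $\xi=+1$, and on $\partial V\cap\{y<0\}$ we have $Y=-1$. So the monotone coupling preserves the inequality $X\ge Y$ on $V$. It remains to achieve $X_{t_0}\ge Y_0$ on $V$, except with probability $\eps$, at some time $t_0\le\Theta$.

$(iii)$ \emph{The initial layer.} Let $R'=R\cap\{y\le2.4H\}$. Let $X'$ be the dynamics of $\pi^-_{R'}$ from the all minus state, so that $X\ge X'$ on $V$. It lies below a stationary copy. Near a site $z$, it lies above the dynamics of $\pi^-_{R'\cap(z+[-r,r]^2)}$ from the all minus state. By Lemma \ref{lem:two}, the latter is within $e^{Cr^2-t/\Theta}$ of equilibrium at time $t$. By \eqref{mix}, there is thus $t_0\le\Theta$ such that $X'_{t_0}$ differs from the stationary copy at $z$ with probability at most $\eps$. Summing over $z$, the law of $X'_{t_0}$ is within $\eps$ of $\pi^-_{R'}$.

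On the other hand, by \eqref{fluct}, the interface of $Y_0$ lies above height $2.5H$ except with probability $\eps$. By \eqref{mix}, the law of $Y_0$ on $V$ is also within $\eps$ of the marginal of $\pi^-_{R'}$. This gives the required coupling, and we take $T=t_0+t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cap}]
Write $P=P_T$, $S=S_{0.4}$ and $S'=S_{0.8}$. Indicator functions will also denote multiplication operators. Lemma \ref{lem:clear} with interpolation, and the spectral theorem, give
\begin{equation}\label{c1}
\|P\one_S\|_{2\to2}^2\le\tfrac{49}{50},\qquad\|f-Pf\|^2\le T\,\D(f).
\end{equation}

Reveal $V\cap\{y<0.4H\}$ and explore from it. Let $E$ be the conditional expectation given this exploration. Let $F$ be the event that only sites of height at most $H/2$ are revealed, so that $S^c\subset F$. The unrevealed set has a plus boundary condition, and on $S^c$ it contains no long minus cluster. Proposition \ref{prop:small} gives
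\begin{equation}\label{c2}
\|(f-Ef)\one_{S^c}\|\le(\Theta\,\D(f))^{1/2}+\eps\|f\|.
\end{equation}

Let $\zeta=\pi_V^\xi(\,\cdot\mid\sigma=-1\text{ on }V\cap\{y\le H/2\})$. Lemma \ref{lem:conf} and \eqref{scales} give $\zeta(S')\le\eps$. On $F$, the conditional law given the exploration dominates $\zeta$. Moreover $\zeta P_t$ dominates $\zeta$, by comparison with the dynamics in which the lower spins are kept equal to $-1$. As $S'$ is decreasing, the operator $\one_FEP^i\one_{S'}$ has norm at most $\eps$ on $L^\infty$, for every $i$. Interpolating and taking the adjoint,
\begin{equation}\label{c3}
\|\one_{S'}P^i\one_FE\|_{2\to2}\le\eps .
\end{equation}

Set $\psi=|f-Pf|+P\one_{S^c}|f-Ef|$. Pointwise, we have
$$
|f|\le P\one_S|f|+P\one_FE|f|+\psi .
$$
We iterate this inequality $r$ times. Using $(P\one_S)^i\le P^i$ on nonnegative functions, we get
$$
\one_{S'}|f|\le(P\one_S)^r|f|+\sum_{i=1}^r\one_{S'}P^i\one_FE|f|+\sum_{i=0}^{r-1}P^i\psi .
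$$
By \eqref{c1} and \eqref{c3}, the first two terms have norm at most $\eps\|f\|$. The last one has norm at most $r\|\psi\|$, which is controlled by \eqref{c1} and \eqref{c2}.
\end{proof}

\section{Long time behavior in a bounded domain}\label{s:box}

Let $\Lambda\subset\{1,\dots,L\}^2$ and $\pi=\pi_\Lambda^+$. Let $\M=\M(\sigma)$ be the union of the long minus clusters. Whether a site belongs to $\M$ depends only on the spins within distance $r$ of it. In view of Proposition \ref{prop:small}, it remains to treat the event $\M\ne\emptyset$.

\subsection{Covering the droplets by caps}

A \emph{scale} is a power of two $\delta\in[L^{-1/3},1]$. To it we attach the width and the height
$$
\ell=\ell_\delta:=9r^2\delta^{-2},\qquad H=H_\delta:=\delta\ell .
$$
A \emph{frame} is a tuple $\kappa=(\delta,s,p,q)$, where $\delta$ is a scale, $|s|\le\frac14$, $p\in\ell\Z$ and $q\in\frac H{10}\Z$. It defines the height $y(z)=z_2-sz_1-q$ and the block
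$$
R_\kappa:=\{z\in\Z^2:\ |z_1-p|\le4\ell,\ 0\le y(z)\le2H\}.
$$
We only keep the frames whose block meets $\Lambda$. Note that \eqref{scales} holds with $n=8\ell+1$. We introduce two events.
\begin{itemize}
\item $A_\kappa$ is the event that $\M\cap\{y\ge0\}\subset R_\kappa$ and that $\M$ meets $\{y\ge0.9H\}$.
\item $B_\kappa$ concerns the far set $\M_p=\{z\in\M:|z_1-p|>5\ell\}$. It requires that $y<0$ on $\M_p$. If $r\delta\le1$, it also requires a \emph{witness}, that is a site $z\in\M_p$ with $y(z)\ge-2r\delta|z_1-p|$.
\end{itemize}
The event $A_\kappa$ says that there is a cap to remove. The event $B_\kappa$ does not depend on the spins in $R_\kappa$. It nearly determines the slope, even after the cap has been removed, and this limits how often the dissipation at one site is used.

\begin{lemma}[Covering]\label{lem:cover}
The following holds for every $\sigma$.
\begin{itemize}
\item[(a)] If $\M\neq\emptyset$, then for a set of slopes $s$ of measure at least $\frac14$, there is a frame $\kappa$ of slope $s$ with $\sigma\in A_\kappa\cap B_\kappa$.
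\item[(b)] For every site $z$ and every scale $\delta$,
$$
\int_{-1/4}^{1/4}\sum_{p,q}\one_{\{z\in R_\kappa\}}\one_{B_\kappa}(\sigma)\,ds\le Cr\delta .
$$
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ \emph{Choice of the scale.} The function $\varphi(s)=\max_{z\in\M}(z_2-sz_1)$ is convex on $\mathbb R$, and the measure $\varphi''$ has mass at most $L$. Let $m(s,\delta)=\varphi''([s-\delta,s+\delta])$. This is the diameter of the set of abscissas of the maximizers, for slopes in $[s-\delta,s+\delta]$.

Let $\delta_0<2L^{-1/3}$ be the smallest scale. Since $\int m(s,\delta_0)\,ds\le2\delta_0L$, the slopes with $m(s,\delta_0)>\ell_{\delta_0}$ have measure at most $2/r^2$. We discard them.

For each scale with $r\delta\le1$, we also discard the slopes such that
\begin{equation}\label{bad}
m(s,2\delta)>\ell_\delta/4\quad\text{and}\quad m(s,r\delta)<20\ell_\delta .
\end{equation}
To estimate their measure, cut $[-\frac14,\frac14]$ into at most $2/(r\delta)$ intervals of length at most $r\delta/2$. If such an interval contains a solution of \eqref{bad}, then its $2\delta$-neighborhood has mass less than $20\ell_\delta$. The integral of $m(\cdot,2\delta)$ over the interval is then at most $80\delta\ell_\delta$. So the solutions of \eqref{bad} in it have measure at most $320\delta$. Summing over intervals and scales, we have discarded a measure at most $C(\ln L)/r$, which is less than $\frac14$.

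For a remaining slope $s$, let $\delta$ be the largest scale with $m(s,\delta)\le\ell_\delta$. Since $\ell_{2\delta}=\ell_\delta/4$, we have
\begin{equation}\label{good}
m(s,\delta)\le\ell,\qquad\text{and}\qquad m(s,r\delta)\ge20\ell\ \text{ if }r\delta\le1 .
\end{equation}

$(ii)$ \emph{Proof of (a).} Let $z^*$ be a maximizer for the slope $s$. Choose $p,q$ so that $|z_1^*-p|\le\ell$ and $0.9H\le y(z^*)\le H$. Let $z\in\M$ satisfy $y(z)\ge0$, and let $z'$ be a maximizer for the slope $s-\delta$. By \eqref{good},
$$
\delta z_1\le y(z)+\delta z_1\le y(z')+\delta z_1'\le H+\delta(z_1^*+\ell).
$$
Hence $z_1\le z_1^*+2\ell$, and symmetrically $z_1\ge z_1^*-2\ell$. This proves $A_\kappa$ and the first requirement of $B_\kappa$.

If $r\delta\le1$, then \eqref{good} provides a maximizer $z$, for a slope within $r\delta$ of $s$, with $|z_1-z_1^*|\ge10\ell$. It belongs to $\M_p$, and
$$
y(z)\ge y(z^*)-r\delta|z_1-z_1^*|\ge-2r\delta|z_1-p|.
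$$
So it is a witness.

$(iii)$ \emph{Proof of (b).} The condition $z\in R_\kappa$ leaves at most $9$ values of $p$ and, for each $s$, at most $21$ values of $q$. This settles the case $r\delta>1$.

Otherwise fix $p$. Suppose that $z\in R_\kappa$ and that $B_\kappa$ holds with a witness $z'$ to the right of $p$. Let $s_+$ be the largest slope of a segment from $z$ to a site of $\M_p$ to the right of $p$. This number does not depend on $s$ or $q$. Since $y(z)\ge0$ and $y<0$ on $\M_p$, we have $s>s_+$. Since $z_1'-z_1\ge\max(\ell,|z_1'-p|/5)$, we also have
$$
s_+-s\ge\frac{y(z')-y(z)}{z_1'-z_1}\ge-10r\delta-2\delta .
$$
Thus $s$ lies in a fixed interval of length $12r\delta$. Witnesses to the left of $p$ are treated in the same way.
\end{proof}

\subsection{Summing over the caps, proof of Theorem \ref{th:gap}}

\begin{proof}[Proof of Theorem \ref{th:gap}]
Bounded values of $L$ are covered by enlarging $C$, so we take $L$ large. Fix a frame $\kappa$. Reveal all spins outside $R_\kappa$, and then repeatedly the neighbors of revealed minus sites of nonnegative height. The unrevealed set $V\subset R_\kappa\cap\Lambda$, with its boundary condition, satisfies the assumptions of Theorem \ref{th:cap} up to a translation.

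On $A_\kappa$, a minus cluster meeting $\{y\ge0\}\setminus R_\kappa$ is not long. Hence no site of $\M\cap R_\kappa$ is revealed. Moreover, there is a long minus path within distance $r$ of any site of $\M$, and $H\ge9r^2$. So $A_\kappa$ implies the event $S_{0.8}$ for $V$. As $B_\kappa$ is determined by the revealed spins, Theorem \ref{th:cap} gives
$$
\pi(f^2\one_{A_\kappa\cap B_\kappa})\le\Theta\,\delta^{-4}\sum_{z\in R_\kappa\cap\Lambda}\pi\big(\one_{B_\kappa}(f-E_zf)^2\big)+\eps\|f\|^2 .
$$
We sum over $\delta,p,q$, which take at most $L^C$ values for each slope, and integrate over $s$. Using Lemma \ref{lem:cover}(a) on the left and (b) on the right, we obtain
$$
\tfrac14\,\|f\one_{\{\M\ne\emptyset\}}\|^2\le\Theta\sum_\delta\delta^{-3}\,\D(f)+\eps\|f\|^2\le\Theta L\,\D(f)+\eps\|f\|^2 .
$$
If $\pi(f)=0$, adding Proposition \ref{prop:small} yields $\|f\|^2\le\Theta L\,\D(f)+\eps\|f\|^2$. The last term is absorbed by the left-hand side.
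\end{proof}

\section{Long time behavior in the plus phase}\label{s:plus}

\subsection{Proof of the upper bound in Theorem \ref{th:FH}}

We use the usual comparison with a finite square, as in \cite{MT,LMST}. Let $\Lambda=\{-n,\dots,n\}^2$, and let $P^\Lambda_t$ be the semigroup of $\pi^+_\Lambda$. By monotonicity, $P_t\sigma_0\le P_t^\Lambda\sigma_0$. The marginal of $\pi^+$ on $\Lambda$ has density at most $e^{Cn}$ with respect to $\pi_\Lambda^+$. By \eqref{mix}, $\pi_\Lambda^+(\sigma_0)\le\pi^+(\sigma_0)+Ce^{-cn}$. Since $P_t\sigma_0-\pi^+(\sigma_0)$ has mean zero,
$$
\CC(t)\le2\,\pi^+\Big(\big(P_t\sigma_0-\pi^+(\sigma_0)\big)_+\Big)\le Ce^{-cn}+2e^{Cn-t\gap(\Lambda)}.
$$
Take $n=\lfloor\sqrt t\,e^{-A(\ln t)^{2/3}}\rfloor$ with a large constant $A$. By Theorem \ref{th:gap}, $t\gap(\Lambda)\ge2Cn$, and the upper bound follows. \qed

\subsection{Proof of the lower bound in Theorem \ref{th:FH}}

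We use a coarse-grained droplet volume, in the spirit of \cite{BM}, and the forward-backward martingales of Lyons and Zheng \cite{LZ}. Let $n$ be large, $r=\lceil(\ln n)^{10/9}\rceil$, $\Lambda=\{1,\dots,n\}^2$ and $t=n^2/r^7$. Let $g_z$ be the indicator that the box $z+[-r,r]^2$ contains a minus path of diameter at least $r$. Set $\Phi=\sum_{z\in\Lambda}g_z$. A spin flip changes $\Phi$ by at most $Cr^2$.

$(i)$ \emph{Few flips change $\Phi$.} Call \emph{contour} a connected set of dual edges separating opposite spins. Suppose that flipping $v$ changes $g_z$. When $\sigma_v=+1$, the configuration restricted to the box has a minus cluster of diameter in $[r/2-1,r)$. This cluster does not touch two opposite sides of the box, so its boundary contains a contour of diameter at least $r/2-2$. Whatever the value of $\sigma_v$, a contour of diameter at least $r/5$ thus passes within distance $3r$ of $v$.

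Tile the plane by squares of side $r$. Let $N(\sigma)$ count those within distance $5r$ of $\Lambda$ that meet such a contour. Denoting by $\sigma^v$ the flipped configuration, we have
\begin{equation}\label{bracket}
\sum_v\big(\Phi(\sigma^v)-\Phi(\sigma)\big)^2\le Cr^6N(\sigma).
\end{equation}
In the Edwards--Sokal coupling, contour edges are open for the dual random-cluster model, which is subcritical. In that model, the center of a box of radius $k$ is connected to its boundary with probability at most $Ce^{-ck}$, whatever the configuration outside \cite{DRT}. If $N\ge n$, we can select $\lceil cn\rceil$ of the counted squares at mutual distance at least $2r$. Since $r/\ln n\to\infty$, a union bound gives $\pi^+(N\ge n)\le e^{-crn}$.

$(ii)$ \emph{The volume moves slowly.} Let $\Phi_t$ be the value of $\Phi$ along the stationary dynamics. By reversibility, $2(\Phi_t-\Phi_0)$ is the difference of the Dynkin martingales of $\Phi$ for the process and for its time reversal. The time spent in $\{N\ge n\}$ exceeds $1/n$ with probability at most $nte^{-crn}$. Otherwise, since $N\le Cn^2$, \eqref{bracket} bounds both brackets by $Cr^6nt$. The jumps are at most $Cr^2$. Bernstein's inequality for martingales gives
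$$
\mathbb P\big(|\Phi_t-\Phi_0|\ge n^2/8\big)\le nte^{-crn}+4\exp\Big(-\frac{cn^4}{r^6nt+r^2n^2}\Big)\le e^{-c'rn}.
$$

$(iii)$ \emph{Conclusion.} Let $A$ be the event that $\sigma=-1$ on $\partial\Lambda$, so that $\pi^+(A)\ge e^{-Cn}$. Given $A$, the law in $\Lambda$ is $\pi_\Lambda^-$. A box that is not crossed vertically by pluses, diagonal steps allowed, is crossed horizontally by minuses. So \eqref{tail} gives $\pi^+(\Phi\mid A)\ge n^2/2$, as well as $\pi^+(\Phi)\le1$. By $(ii)$, $\pi^+(P_t\Phi\mid A)\ge n^2/4$. Hence $\Var_{\pi^+}(P_t\Phi)\ge e^{-Cn}$.

Let $\Psi=Cr^2\sum_v\sigma_v$, the sum running over the sites within distance $r$ of $\Lambda$. The functions $\Psi\pm\Phi$ are increasing, and so are their images by $P_t$. The FKG inequality applied to these two images gives
$$
\Var_{\pi^+}(P_t\Phi)\le\Var_{\pi^+}(P_t\Psi)\le Cr^4n^4\,\CC(2t).
$$
Thus $\CC(2n^2/r^7)\ge e^{-Cn}$. The function $\CC$ is nonincreasing and $r^{7/2}=o((\ln n)^4)$, so the lower bound follows. \qed

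\end{document}
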